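\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=3pt}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Jac}{\mathfrak J}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
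\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

\title{The global Torelli theorem for cubic fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^6$ be a smooth complex cubic fivefold. Its intermediate Jacobian is a principally polarized abelian variety of dimension $21$. We prove that it determines $X$: two smooth cubic fivefolds with isomorphic polarized Hodge structures are projectively isomorphic. No genericity assumption, level structure or theta characteristic is needed. The main tool is a system of bilinear differential equations of order four for the theta function, whose leading terms come from multiplication in the Jacobian ring. To obtain them, we parametrize an open part of the theta divisor by Hodge classes of square $-14$ on cubic sixfolds containing $X$, and we move $X$ among the hyperplane sections of such a sixfold. The equations are proved for an open set of cubics and then extend to all smooth ones.
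\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Torelli's theorem recovers a smooth projective curve from its polarized Jacobian. The \emph{global Torelli problem} for hypersurfaces asks whether every smooth hypersurface of given degree and dimension is determined by the polarized integral Hodge structure on its primitive middle cohomology. The \emph{generic Torelli problem} asks this only for a general hypersurface. It can be attacked through the infinitesimal variation of Hodge structure, which is given by multiplication in the Jacobian ring. The global problem is harder, because the Hodge structure of a single hypersurface does not come with its variation.

Cubic fivefolds are the only hypersurfaces of odd dimension greater than three whose middle cohomology has Hodge level one. For a smooth cubic $X\subset\PP^6_\C$ we have $h^{5,0}=h^{4,1}=0$ and $h^{3,2}=21$, so
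\[
 JX=H^{3,2}(X)^*/H_5(X,\Z)
\]
is a principally polarized abelian variety. To give it is the same as to give the polarized Hodge structure $H^5(X,\Z)$.

We use the following notation throughout. Let $V$ be the seven-dimensional space of linear forms and $S=\Sym V$. If $X$ has equation $f\in S_3$, let $\Jac=\Jac_f$ be the Jacobian ideal and $R=R_f=S/\Jac$. The ring $R$ is Gorenstein, and we write $\res:R_7\to\C$ for an isomorphism on its socle. By Griffiths' residue description \cite{Gri69}, $H^{3,2}(X)\simeq R_2$, so the tangent space of $JX$ is
\[
 T=T_f=R_2^*\subset S_2^*.
\]
An element $A\in S_2^*$ is a symmetric $7\times7$ matrix. For $\ell\in V$ we write $A\ell\in V^*$ for the functional $m\mapsto A(\ell m)$.

\subsection{Previous results}
Global Torelli for cubic threefolds is due to Clemens and Griffiths \cite{CG72}. In that case the theta divisor has a unique singular point, whose tangent cone is the cubic; see \cite{Bea82}. Voisin proved global Torelli for cubic fourfolds \cite{Voi86}. For cubics of higher dimension, the general results in the literature are generic ones \cite{CG80,Don83}. In particular, Donagi's theorem \cite{Don83} shows that the period map of cubic fivefolds has degree one onto its image.

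Collino identified the intermediate Jacobian of a general cubic fivefold with the Albanese variety of its surface of planes \cite{Col86}. This surface and the family of intermediate Jacobians were studied further by Iliev and Manivel \cite{IM08} and by Mboro \cite{Mbo23}. The Torelli problem for all smooth cubic fivefolds is discussed by Gonz\'alez-Aguilera, Liendo, Montero and Villaflor Loyola \cite{GLMV}, who rule out a possible counterexample coming from automorphisms of the Klein cubic.

\subsection{Main results}
Our main result solves the global problem in dimension five.

\begin{theorem}\label{thm:torelli}
Let $X,X'\subset\PP^6_\C$ be smooth cubic fivefolds. If $JX\simeq JX'$ as principally polarized abelian varieties, then $X$ and $X'$ are projectively isomorphic.
\end{theorem}

The intermediate Jacobian has a distinguished symmetric theta divisor $\Theta$, singled out by monodromy. One ingredient of the proof is that $\Theta$ has multiplicity seven at the origin, with tangent cone $\det|_T$ (Proposition~\ref{prop:cone}). This does not prove Theorem~\ref{thm:torelli}. An isomorphism of polarized Hodge structures need not respect the distinguished theta divisors, so it may carry this singular point to a different one, and we have no description of the whole singular locus.

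We therefore look for a structure that is present at \emph{every} point of $JX$. Regard an element $D\in\Sym T$ as a differential operator with constant coefficients on $T$. For a theta function $\theta$ of $JX$, define Hirota's bilinear expression
\begin{equation}\label{eq:hirota}
 [D](z)=D(\partial_y)\bigl(\theta(z+y)\,\theta(z-y)\bigr)\big|_{y=0}.
\end{equation}
For $\ell\in V$, let $C_\ell\in\Sym^3T$ be the operator given by the symmetric trilinear form
\begin{equation}\label{eq:C}
 C_\ell(P_1,P_2,P_3)=\res(\ell P_1P_2P_3),\qquad P_i\in R_2=T^*.
\end{equation}

\begin{theorem}\label{thm:hirota}
Let $X$ be any smooth cubic fivefold. Let $B_i\in T$ and $\ell_i\in V$ be finitely many elements with $\sum_iB_i\ell_i=0$ in $V^*$. Then there are $Q\in\Sym^2T$ and $e\in\C$ such that
\[
 \Bigl[\sum_iB_iC_{\ell_i}+Q+e\Bigr]=0.
\]
\end{theorem}

These equations play the part that the Kadomtsev--Petviashvili equation plays in Dubrovin's approach to the Torelli theorem for curves \cite{Dub81}. Equations of this shape are dual to the quartic tangent cones of second order theta functions studied by Beauville and Debarre \cite{BD89}.

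We derive them from a parametrization of $\Theta$. If $X$ is a hyperplane section of a smooth cubic sixfold $Y$, a primitive integral Hodge class $\gamma\in H^6(Y,\Z)$ has an Abel--Jacobi invariant $\nu_\gamma(X)\in JX$. The intersection form is negative definite on such classes.

\begin{theorem}\label{thm:param}
With this notation, the following hold.
\begin{enumerate}
\item If $\gamma^2>-18$, then $\nu_\gamma(X)\in\Theta$.
\item For $X$ in a nonempty analytic open set of cubic fivefolds, the points $\nu_\gamma(X)$ with $\gamma^2=-14$ fill a nonempty analytic open subset of $\Theta$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove the strong form of Theorem~\ref{thm:torelli}, that every isomorphism $JX\simeq JX'$ is induced up to sign by an isomorphism of cubics.
\end{remark}

\subsection{Outline of the proofs}
The family of theta divisors extends over the cubics with one node, and the transformation law of the theta function computes the restriction of $\OO(\Theta)$ to the zero section. It is $\OO(-21)$ on the space of cubics, and it has degree $-9$ on a Lefschetz pencil of hyperplane sections of a cubic sixfold. We use this negativity twice.

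First, if $k$ is the generic multiplicity at the origin, the leading Taylor coefficient of $\theta$ is a covariant of degree $3k-21$ in $f$. A degeneration to the Segre cubic fivefold gives $k\leq7$, so the covariant is independent of $f$ and must be the determinant. Reading Taylor coefficients of theta functions as covariants is a classical device for curves; see \cite{CFG17} for genus two. The analogous degeneration of cubic threefolds was studied by Gwena \cite{Gwe05}.

Second, $\OO(\Theta)$ has degree at most $-9+|\gamma^2|/2$ on the normal function of $\gamma$, which gives Theorem~\ref{thm:param}(i). For part~(ii), we build a class of square $-14$ on the sum of two cubic surfaces from a Hadamard matrix, and we check that the Abel--Jacobi map has rank $20$ there.

Thus a general point of $\Theta$ comes with a sixfold $Y$, and it stays on the theta divisor when the hyperplane moves. Differentiating this fact and applying the heat equation gives Theorem~\ref{thm:hirota} on an open set of cubics, and analytic continuation gives it everywhere. The calculation rests on a symmetry of derivatives of relative periods, of the kind that makes normal functions Lagrangian in the work of Donagi and Markman \cite{DM96}.

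Finally, if $JX\simeq JX'$, we apply the equations coming from $X$ to the tangent cone coming from $X'$. This forces the operators $C_\ell$ of the two cubics to agree, and Donagi's symmetrizer argument then identifies the Jacobian ideals.

\subsection{Organization}
Section~\ref{sec:families} collects the linear algebra and computes the degrees above. Section~\ref{sec:origin} determines the tangent cone at the origin. Sections~\ref{sec:sixfolds}, \ref{sec:hirota} and~\ref{sec:torelli} prove Theorems~\ref{thm:param}, \ref{thm:hirota} and~\ref{thm:torelli}, in this order.

\section{The theta divisor in families}\label{sec:families}

Subsection~\ref{sub:matrices} describes the position of $T$ among symmetric matrices, for every smooth cubic. Subsection~\ref{sub:theta} fixes conventions for theta functions, and Subsection~\ref{sub:nodal} extends the theta divisor over nodal cubics.

\subsection{Jacobian rings and symmetric matrices}\label{sub:matrices}

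\begin{lemma}\label{lem:factors}
Let $g$ define a smooth cubic hypersurface of any dimension.
\begin{enumerate}
\item The quadrics in $(\Jac_g)_2$ divisible by a given nonzero linear form span a space of dimension at most one. In particular, for a cubic fivefold and $0\neq m\in V$, multiplication by $m$ from $V$ to $R_2$ has rank at least six.
\item The linear forms that divide a nonzero element of $(\Jac_g)_2$ form a subset of dimension at most one in the projective space of linear forms.
\end{enumerate}
\end{lemma}

\begin{proof}
Every basis of $(\Jac_g)_2$ is a regular sequence. So an ideal generated by $r$ linear forms contains at most $r$ independent elements of $(\Jac_g)_2$. The case $r=1$ is~(i). Consider a component of the cone of products of two linear forms in $(\Jac_g)_2$. Its tangent space at a general point $uv$ lies in the ideal $(u,v)$, so the component has dimension at most two. This gives~(ii).
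\end{proof}

\begin{lemma}\label{lem:matrices}
Let $f$ define a smooth cubic fivefold.
\begin{enumerate}
\item For $r=1,\dots,6$, the matrices of rank at most $r$ in $T$ form a set of dimension $0,6,11,15,18,20$, respectively. No nonzero polynomial in the span of the $(r+1)\times(r+1)$ minors vanishes on $T$.
\item A general two-dimensional subspace $\langle u,v\rangle\subset V$ is the kernel of a matrix in $T$, and $u^2,uv,v^2$ are independent in $R_2$.
\item The form $\det|_T$ is irreducible. The smooth points of its zero locus are the matrices of rank six whose kernel $\langle u\rangle$ satisfies $u^2\notin\Jac_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $I$ be the ideal of the $(r+1)\times(r+1)$ minors in $\Sym(S_2)$. By classical invariant theory, the quotient is the ring of $O(r)$-invariant functions on $(V^*)^r$, through the map $(p_j)\mapsto\sum_jp_j^2$. It has dimension $7r-\binom r2$. The seven linear equations of $T$ pull back to the functions $\sum_j\partial_if(p_j)$. Together with $p_2=\dots=p_r=0$ these cut out only the origin, so they form a regular sequence on the polynomial ring. The invariant ring is a direct summand, so they are regular on it too. This gives the dimensions. It also gives $I\cap(\Jac_2)=I\cdot(\Jac_2)$, where $(\Jac_2)$ is the ideal of $T$, and this ideal is zero in degree $r+1$.

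(ii) The matrices in $T$ that kill a given two-dimensional subspace form a vector space of dimension at least $15-7=8$. Over an open subset of the Grassmannian these spaces form a vector bundle, of total dimension at least $18$. If its general member had rank $r\leq4$, its image in $T$ would have dimension at least $18-2(5-r)=8+2r$, contrary to~(i). The second assertion follows from Lemma~\ref{lem:factors}(ii), because a general line in $\PP(V)$ misses a given curve.

(iii) The differential of $\det$ vanishes in rank at most five. At a matrix with kernel $\langle u\rangle$ it is a nonzero multiple of $B\mapsto B(u^2)$. This describes the smooth points. By Lemma~\ref{lem:factors}, the forms $[u]$ with $u^2\in\Jac_2$ depend on at most one parameter, and each is killed by a subspace of $T$ of dimension at most $15$. With~(i), the singular locus has dimension at most $18$. For a reducible form on $T$ it would have dimension at least $19$.
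\end{proof}

\subsection{Theta functions}\label{sub:theta}
Let $\Omega$ be the contraction of the volume form with the Euler vector field. For $P\in S_2$, let $\omega_P\in H^{3,2}(X)$ be the residue of $P\Omega/f^3$. A symplectic basis $\alpha_i,\beta_i$ of $H_5(X,\Z)$ gives coordinates $z$ on $T$, with basis $\alpha_1,\dots,\alpha_{21}$, and a period matrix $\tau$. Thus
\begin{equation}\label{eq:coordinates}
 z(P)=z\cdot\pi_f(P),\qquad \pi_f(P)=\Bigl(\int_{\alpha_i}\omega_P\Bigr)_{1\leq i\leq21}.
\end{equation}

Since the degree and the dimension are odd, monodromy preserves a quadratic refinement of the intersection form on $H_5(X,\Z/2)$, with value $1$ on every vanishing cycle \cite{Bea86}. Let $2a_i$ and $2b_i$ be its values on $\alpha_i$ and $\beta_i$, where $a,b\in\{0,\frac12\}^{21}$, and put
\begin{equation}\label{eq:theta}
 \theta(z,\tau)=\sum_{n\in\Z^{21}+a}\exp\bigl(\pi i\,n^t\tau n+2\pi i\,n^t(z+b)\bigr).
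\end{equation}
If a vanishing cycle $\delta$ lies in the span of the $\alpha_i$, then $n(\delta)\in\frac12+\Z$ for every $n$ in this sum. By the transformation law \cite{Igu72}, a change of symplectic basis multiplies
\begin{equation}\label{eq:weight}
 \theta^8\,(dz_1\wedge\dots\wedge dz_{21})^{\otimes4}
\end{equation}
by the exponential of a quadratic form in $z$. In particular, $\Theta=\{\theta=0\}\subset JX$ is independent of the basis.

The derivative of the period map is multiplication in $R$ \cite{CG80}. So we can normalize $\res$ in such a way that the heat equation reads
\begin{equation}\label{eq:heat}
 \partial_\xi\theta=Q_\xi\theta,\qquad Q_\xi(P_1,P_2)=\res(\xi P_1P_2).
\end{equation}
Here $\partial_\xi$ is the derivative with respect to $f$ in the direction $\xi\in S_3$, with $z$ fixed, and $Q_\xi\in\Sym^2T$ acts as a differential operator in $z$. Note that $Q_{\ell P}=C_\ell(P,\cdot,\cdot)$.

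\subsection{Extension over nodal cubics}\label{sub:nodal}
Let $U\subset\PP(S_3)$ be the set of cubics that are smooth or have a single node as their only singularity. Its complement has codimension two. The discriminant $\Delta\subset U$ is irreducible, of degree $7\cdot2^6=448$.

Near a point of $\Delta$, take $\alpha_1$ to be the vanishing cycle. Then $s=\exp(2\pi i\tau_{11})$ is a local equation of $\Delta$, and the other entries of $\tau$ are holomorphic. The Hodge bundle extends to a bundle $\cH$ with local frame $dz_i$. The intermediate Jacobians extend to a family $\cJ$ of semiabelian varieties, the quotient of $\cH^*$ by the sheaf of invariant cycles. In~\eqref{eq:theta} we have $n_1\in\frac12+\Z$, so $s^{-1/8}\theta$ is holomorphic and does not vanish identically on the fibres over $\Delta$. It defines an extension of $\Theta$ to a divisor on $\cJ$. Let $\cN$ be the restriction of $\OO_\cJ(\Theta)$ to the zero section. The same definitions apply to a Lefschetz pencil of hyperplane sections of a cubic sixfold.

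\begin{proposition}\label{prop:degrees}
On $U$ we have
\[
 \cH\simeq\coker\bigl(V^*\otimes\OO(2)\to S_2\otimes\OO(3)\bigr),\qquad\cN\simeq\OO(-21),
\]
where the map is given by the partial derivatives of $f$. On a Lefschetz pencil of hyperplane sections of a smooth cubic sixfold, $\cN$ has degree $-9$.
\end{proposition}

\begin{proof}
\emph{Step 1: the Hodge bundle.} Near a node, the period of $\omega_P$ over the vanishing cycle is bounded, since its exponent is $\frac62-3=0$. The other cycles $\alpha_i$ can be taken away from the node. So $P\mapsto\omega_P$ maps the displayed cokernel holomorphically to $\cH$, and it is an isomorphism off $\Delta$. The cokernel has degree $84-14=70$. Hence $\cH$ has degree $70+448r$ on a general line, where $r\geq0$ is the order of vanishing of the determinant along $\Delta$.

The total space of the corresponding pencil is the blow-up of $\PP^6$ along a complete intersection of two cubics, which has $h^{3,1}=2\cdot28-7=49$. By \cite{Zuc79}, $H^0(\PP^1,\cH\otimes K_{\PP^1})$ is the $(4,2)$-part of the Leray term $H^1(\PP^1,R^5)$ of this total space. Riemann--Roch gives $\deg\cH-21\leq49$. So $r=0$.

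\smallskip\noindent\emph{Step 2: the zero section.} By~\eqref{eq:weight} and the factor $s^{-1/8}$,
\begin{equation}\label{eq:N}
 \cN^{\otimes8}\simeq(\det\cH)^{\otimes4}(-\Delta).
\end{equation}
On $U$ this is $\OO(280-448)=\OO(-168)$. Since $U$ is simply connected, $\cN\simeq\OO(-21)$.

On a pencil of hyperplanes in $\PP^7$, the linear forms make up the bundle $\mathcal V=\OO^6\oplus\OO(1)$. By Step~1, $\cH=(\Sym^2\mathcal V/\mathcal V^*)\otimes\det\mathcal V$, which has degree $8+1+21=30$. A Lefschetz pencil on a cubic sixfold has $3\cdot2^6=192$ singular members. So~\eqref{eq:N} gives $8\deg\cN=120-192=-72$.
\end{proof}

\section{The theta divisor at the origin}\label{sec:origin}

Subsection~\ref{sub:segre} bounds the multiplicity of $\Theta$ at the origin for one cubic. Subsection~\ref{sub:cone} combines this with Proposition~\ref{prop:degrees} to find the tangent cone for all smooth cubics.

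\subsection{The Segre fivefold}\label{sub:segre}
Let $X_0$ be the cubic $\sum_{i=1}^8x_i^3=0$ in the hyperplane $\sum_{i=1}^8x_i=0$ of $\PP^7$. Its singularities are $35$ nodes, the points $p\in\{\pm1\}^8$ with $\sum p_i=0$, taken up to sign. Let $X_t$ be a general pencil through $X_0$. For small $t\neq0$, let $L\subset H_5(X_t,\Z)$ be the subgroup generated by the vanishing cycles $\delta_p$.

\begin{lemma}\label{lem:lattice}
The subgroup $L$ is primitive and isotropic, of rank $21$. For suitable orientations, the linear relations among the $\delta_p$ are exactly those among the matrices $p^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: the relations.} The period of $\omega_P$ over $\delta_p$ tends to $\kappa_pP(p)$, where $\kappa_p\neq0$ is determined up to sign by the Hessian of $X_0$ at $p$. By the symmetry under $\mathfrak S_8$, we can orient the cycles so that all $\kappa_p$ are equal. So every relation among the $\delta_p$ holds among the $p^2$.

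The symmetric $8\times8$ matrices with constant diagonal and zero row sums form the sum of the trivial representation of $\mathfrak S_8$ and an irreducible one of dimension $20$. The matrices $p^2$ have nonzero components in both, so they span a space of dimension $21$. The cycles $\delta_p$ are disjoint, so $L$ is isotropic, of rank at most $21$. Hence the rank is $21$ and the relations agree.

\smallskip\noindent\emph{Step 2: projection from a node.} We have $H_5(X_t,\Z)/L=H_5(X_0,\Z)$, and we must show that this group is torsion free. Write $x=(s+u_1,\dots,s+u_4,-s-v_1,\dots,-s-v_4)$ with $\sum u_i=\sum v_i=0$. The equation of $X_0$ becomes $3s\,g_2+g_3=0$, where $g_k=\sum u_i^k-\sum v_i^k$. So the blow-up $\widehat X_0$ at the node $u=v=0$ is also the blow-up of $\PP^5$ along $Z=\{g_2=g_3=0\}$.

The quadric $g_2=0$ is smooth, so $g_2$ is a local coordinate near $Z$. The equation then shows that each singularity of $Z$ is stably equivalent to a singularity of $X_0$. Thus $Z$ is an irreducible nodal threefold. Let $\widehat Z$ be its blow-up at the nodes.

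The blow-up formula gives $H_5(\widehat X_0,\Z)\simeq H_3(Z,\Z)$. A smooth quadric has torsion-free homology, concentrated in even degrees, so contracting it to a point does not change the torsion of odd homology. Hence $H_5(X_0,\Z)$ has the same torsion as $H_3(\widehat Z,\Z)\simeq H^3(\widehat Z,\Z)$. By \cite{AM72}, this torsion vanishes if $Z$ is rational.

\smallskip\noindent\emph{Step 3: rationality.} The threefold $Z$ contains the disjoint planes $v=u$ and $v=(u_2,u_3,u_4,u_1)$. The blow-up of the quadric $g_2=0$ along these planes is a $\PP^1$-bundle over the flag variety of $\PP^2$. Its fibres are the lines in the quadric that meet both planes. The strict transform of $Z$ has degree $3-1-1=1$ on the fibres, so $Z$ is birational to the flag variety.
\end{proof}

\begin{lemma}\label{lem:upper}
For small $t\neq0$, the theta divisor of $X_t$ has multiplicity at most seven at the origin.
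\end{lemma}

\begin{proof}
Choose the $\alpha_i$ to be a basis of $L$. The sum~\eqref{eq:theta} then runs over all linear forms $n$ on $L$ with $n(\delta_p)\in\frac12+\Z$ for every $p$. By the Picard--Lefschetz formula and the nilpotent orbit theorem \cite{Sch73},
\[
 n^t\tau n=\frac{\log t}{2\pi i}\sum_pn(\delta_p)^2+n^t\tau_0(t)n,
\]
with $\tau_0$ holomorphic at $t=0$. So $t^{-35/8}\theta$ converges, uniformly for $z$ in compact sets, to a finite sum
\[
 \theta_0(z)=\sum_nc_ne^{2\pi i\,n(z)},\qquad c_n\neq0,
\]
over the $n$ with $n(\delta_p)=\pm\frac12$ for all $p$. By Lemma~\ref{lem:lattice}, the quadric $\frac1{16}\sum x_i^2$ defines such a form $n_0$, with $n_0(\delta_p)=\frac12$ for all $p$.

Take an $8\times8$ Hadamard matrix with first row $(1,\dots,1)$. Its other rows are nodes $p_1,\dots,p_7$, and $\sum_pp^2=5\sum_jp_j^2$, since both sides have diagonal entries $35$ and off-diagonal entries $-5$. Hence $\sum_p\delta_p=5\sum_j\delta_{p_j}$. So $n_0$ is the only index in $\theta_0$ with value $\frac12$ on all seven $\delta_{p_j}$. The operator $\prod_{j=1}^7(\partial_{\delta_{p_j}}+\pi i)$ therefore kills every term of $\theta_0$ except that of $n_0$, and the result is nonzero at $z=0$. Thus some derivative of order at most seven is nonzero at the origin, for $\theta_0$ and hence for $\theta$.
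\end{proof}

\subsection{The tangent cone}\label{sub:cone}

\begin{proposition}\label{prop:cone}
For every smooth cubic fivefold, the Taylor expansion of $\theta$ at the origin begins with a nonzero multiple of $\det|_T$.
\end{proposition}

\begin{proof}
Let $k$ be the smallest multiplicity at the origin among smooth cubics, so that $k\leq7$ by Lemma~\ref{lem:upper}. The $k$-th Taylor coefficient is a nonzero section of $\cN\otimes\Sym^k\cH$ on $U$. By Proposition~\ref{prop:degrees}, it is a holomorphic function $\sigma(f,A)$ of $[f]\in U$ and $A\in T_f$, homogeneous of degree $k$ in $A$ and of degree $3k-21$ in $f$. It is invariant under $\SL(V)$, which has no nontrivial characters.

Fix an invertible $A$. The cubics $f$ with $A\in T_f$ form a vector space $S_A$ of dimension $77$. We claim that those not lying over $U$ have codimension at least two in $S_A$. The space $T_f$ has dimension $21$ unless $f$ is a cone, and cones have codimension $22$. So the pairs $(f,A)$ with $f$ not over $U$ form a set of dimension at most $103=28+75$. Since $\GL(V)$ is transitive on invertible matrices, the claim follows.

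By Hartogs' theorem, $\sigma(\cdot,A)$ is a homogeneous polynomial on $S_A$ of degree $3k-21\leq0$. Invertible matrices are dense in $T_f$ for smooth $f$, so this polynomial is not always zero. Hence $k=7$, and $\sigma$ depends only on $A$. An $\SL(V)$-invariant function of degree seven on the invertible symmetric matrices is a constant multiple of the determinant. The constant is nonzero, and $\det|_{T_f}\neq0$ for every smooth $f$ by Lemma~\ref{lem:matrices}.
\end{proof}

\begin{corollary}\label{cor:normal}
For every smooth cubic fivefold, $\Theta$ is irreducible and normal.
\end{corollary}

\begin{proof}
If $\Theta$ were reducible, $JX$ would be a nontrivial product of principally polarized abelian varieties. Then $\det|_T$ would be a product of two forms in complementary sets of variables. By Lemma~\ref{lem:matrices}(iii), one of them is constant, so $\partial_B\det$ vanishes on $T$ for some $B\neq0$. But $\partial_B\det$ is a nonzero combination of $6\times6$ minors, which contradicts Lemma~\ref{lem:matrices}(i). An irreducible theta divisor is normal \cite[Theorem~1]{EL97}.
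\end{proof}

\section{Cubic sixfolds and the theta divisor}\label{sec:sixfolds}

This section proves Theorem~\ref{thm:param}. Subsection~\ref{sub:height} gives part~(i), Subsection~\ref{sub:class} constructs a suitable class of square $-14$, and Subsection~\ref{sub:relative} deforms it.

\subsection{Hodge classes of small square}\label{sub:height}
Let $Y\subset\PP^7$ be a smooth cubic, $X$ a smooth hyperplane section, and $\gamma$ a primitive integral Hodge class, viewed in $H_6(Y,\Z)$. It lifts to $\widetilde\gamma\in H_6(Y\setminus X,\Z)$, uniquely up to tubes over $H_5(X,\Z)$. A class in $H^{3,2}(X)$ is the residue of a class in $F^4H^6(Y\setminus X)$, unique up to $H^{4,2}(Y)$, on which $\gamma$ vanishes. So integration over $\widetilde\gamma$, divided by $2\pi i$, defines a point
\[
 \nu_\gamma(X)\in H^{3,2}(X)^*/H_5(X,\Z).
\]
This is the value of the normal function of $\gamma$. On a Lefschetz pencil it extends to a holomorphic section $\nu$ of $\cJ$, whose class in $H^1(\PP^1,R^5)$ is, up to sign, the Leray component of $\gamma$ \cite{Zuc76,EZ84}.

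\begin{proof}[Proof of Theorem~\ref{thm:param}(i)]
Choose a Lefschetz pencil containing $X$. We compute the degree of $\mathcal L=\OO_\cJ(\Theta)\otimes\cN^{-1}$ on $\nu$ in the usual way; compare \cite{Hai13}. Over the smooth members, the norm $|\theta|\exp(-\pi\,y^t(\operatorname{Im}\tau)^{-1}y)$, with $y=\operatorname{Im}z$, defines a metric on $\mathcal L$ that is trivial along the zero section. Its Chern form is the polarization $\omega$, regarded as a form with constant coefficients in the real coordinates given by the lattice.

The fibres of $\cJ$ are connected, so $\nu$ is homotopic to a smooth section $\nu'$ that vanishes near the singular members. The closed form $d\nu'$, with values in the local system, has compact support and represents the class of $\nu$. By multiplicativity of the Leray spectral sequence,
\[
 \deg\nu^*\mathcal L=\int\nu'^*\omega=\frac12\int\langle d\nu'\wedge d\nu'\rangle=\pm\frac12\gamma^2.
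\]
Proposition~\ref{prop:degrees} now gives $\deg\nu^*\OO_\cJ(\Theta)\leq-9+|\gamma^2|/2<0$. So $\nu$ is contained in $\Theta$.
\end{proof}

\subsection{A nondegenerate class of square \texorpdfstring{$-14$}{-14}}\label{sub:class}
Let $F$ be the equation of $Y$. Since $\gamma$ has type $(3,3)$, the period
\[
 b_\gamma(P,P')=\int_\gamma\operatorname{Res}\frac{PP'\,\Omega}{F^4}
\]
depends only on the classes of the quadrics $P,P'$ in the $28$-dimensional space $(R_F)_2$.

\begin{definition}
The Hodge class $\gamma$ is \emph{nondegenerate} if $b_\gamma$ is a nondegenerate form on $(R_F)_2$.
\end{definition}

\begin{proposition}\label{prop:class}
Some smooth cubic sixfold has a nondegenerate primitive integral Hodge class of square $-14$.
\end{proposition}

\begin{proof}
\emph{Step 1: joins of lines.} Let $g$ define a smooth cubic surface, and put $F=g(x)+g(y)$, so that $R_F=R_g\otimes R_g$. Let $E$ be the primitive cohomology of the surface with the sign of the form changed. It is the root lattice $E_6$, and the primitive parts of the lines generate its dual $E^*$. Periods of the forms $P\Omega/g^2$ give an isomorphism
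\[
 \lambda:E\otimes\C\longrightarrow(R_g)_2^*.
\]

Consider a linear subspace of middle dimension in a smooth cubic $\sum_iu_iq_i=0$, defined by the linear forms $u_i$. Its primitive class is represented in the Jacobian ring, up to a universal nonzero constant, by the Jacobian determinant of $(u_1,q_1,u_2,q_2,\dots)$ \cite{Vil22}. The join of a line in the first surface and a line in the second is a three-space in $Y$, and its determinant is the product of those of the two lines. So taking primitive parts of joins defines a linear map
\[
 j:E^*\otimes E^*\longrightarrow H^6_{\mathrm{prim}}(Y,\Q).
\]
By the cup product formula \cite{CG80}, the periods of $j(t)$ on $(R_F)_4$ are a fixed nonzero multiple of $(\lambda\otimes\lambda)(t)$ in bidegree $(2,2)$, and are zero in the other bidegrees. For the same reason, $j(t)^2$ is a fixed multiple of $|t|^2$.

A three-space $\Pi\subset Y$ has normal bundle with Chern class $(1+h)^4/(1+3h)$, where $h$ is the hyperplane class. So $\Pi^2=-5$, and its primitive part has square $-16/3$. The primitive part of a line has norm $4/3$. Hence
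\[
 j(t)^2=-3|t|^2.
\]
We can write $j(t)=\sum a_i\Pi_i-\frac a3h^3$, with integers $a_i$ and $a=\sum a_i$. Its square is an integer minus $a^2/3$. So $j(t)$ is integral whenever $3|t|^2\in\Z$.

\smallskip\noindent\emph{Step 2: the class.} Take
\[
 g=\sum_{0\leq i<k<l\leq3}x_ix_kx_l+\varepsilon\sum_{i=0}^3x_i^3,\qquad0<\varepsilon\ll1,
\]
a smoothing of the Cayley cubic, whose nodes are the coordinate points $p_0,\dots,p_3$. The vanishing cycles $\delta_0,\dots,\delta_3$ are orthogonal roots of $E$. All subsystems $4A_1$ of $E_6$ are conjugate, and the extended Dynkin diagram gives the following description. There are unit vectors $e_1,e_2,e_3$ with sum zero, spanning the orthogonal plane, such that $E$ is generated by the $\delta_i$ and the roots
\[
 r_k=\tfrac12(\delta_0+\delta_k)+e_k,\qquad k=1,2,3.
\]
Define a bilinear form $t$ on $E\otimes\Q$ by $t(\delta_i,e_k)=t(e_k,\delta_i)=0$ and
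\[
 \bigl(t(\delta_i,\delta_k)\bigr)=\begin{pmatrix}1&1&1&1\\1&1&-1&-1\\1&-1&1&-1\\1&-1&-1&1\end{pmatrix},\qquad
 \bigl(t(e_i,e_k)\bigr)=\frac12\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix}.
\]
It is nondegenerate. The values $t(\delta_i,r_k)$ and $t(r_k,\delta_i)$ are integers, $t(r_k,r_k)=1$, and $t(r_i,r_k)=\frac12\pm\frac12$ for $i\neq k$. So $t\in E^*\otimes E^*$. In orthonormal bases, the first block has sixteen entries $\pm\frac12$, and the second is alternating with entries $\pm1/\sqrt3$. Thus $|t|^2=4+\frac23$, and $\gamma=j(t)$ is integral with $\gamma^2=-14$.

\smallskip\noindent\emph{Step 3: nondegeneracy.} The space $(R_F)_2$ has summands of bidegrees $(2,0)$, $(1,1)$ and $(0,2)$. By Step~1, the middle one is orthogonal to the others, and $b_\gamma$ pairs the outer two perfectly, since $t$ is nondegenerate.

To treat the middle summand, let $\varepsilon\to0$. There is a constant $\kappa\neq0$ with $\varepsilon^{1/2}\lambda(\delta_i)\to\pm\kappa p_i^2$. The periods $\lambda(e_k)$ stay bounded, because multiples of the $e_k$ are represented by cycles away from the nodes. Hence
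\[
 \varepsilon\,(\lambda\otimes\lambda)(t)\longrightarrow\frac{\kappa^2}4\sum_{i,k}\pm\,p_i^2\otimes p_k^2.
\]
In the basis $x_iy_k$ of the middle summand, the limit is a diagonal form with sixteen nonzero entries. So $\gamma$ is nondegenerate for small $\varepsilon$.
\end{proof}

\subsection{Relative periods}\label{sub:relative}
Fix $(Y_0,\gamma)$ as in Proposition~\ref{prop:class}, with equation $F_0$. Choose coordinates $x_1,\dots,x_7,w$ such that $w=0$ is a general hyperplane. For $F$ near $F_0$, write
\begin{equation}\label{eq:F}
 F=f+wq+w^2m+w^3m_0,\qquad f\in S_3,\quad q\in S_2,\quad m\in V,\quad m_0\in\C.
\end{equation}
The cubic $f$ is smooth. By Lemma~\ref{lem:factors}(ii), $w$ divides no nonzero element of $(\Jac_F)_2$, so $q\neq0$ in $R_2$. We extend elements of $T_f$ to quadrics in all eight variables by first setting $w=0$.

In $\PP^7\setminus\{wF=0\}$, let $G$ be the tube over $\widetilde\gamma$ and let $G_i$ be the double tube over $\alpha_i$. For $z\in\C^{21}$, and for a rational function $\phi$ of degree $-8$ with poles along $wF=0$, put
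\[
 \langle\phi\rangle=\int_G\phi\,\Omega-\sum_iz_i\int_{G_i}\phi\,\Omega.
\]
We scale $\Omega$ on $\PP^7$ so that $\int_{G_i}P\,\Omega/(wF^3)=\pi_f(P|_{w=0})_i$. Let
\begin{equation}\label{eq:Z}
 \cZ=\bigl\{(F,z):\ \langle P/(wF^3)\rangle=0\ \text{for all quadrics }P\bigr\}.
\end{equation}
The equations with $P$ divisible by $w$ say that $\gamma$ remains a Hodge class. The others then say that $z$ represents $\nu_\gamma(X)$. We shrink $\cZ$ around the point over $F_0$ so that $\gamma$ stays nondegenerate.

Differentiating~\eqref{eq:Z} shows that the tangent vectors $(\xi,\dot z)$ to $\cZ$ are the solutions of
\begin{equation}\label{eq:tangent}
 \dot z(P)=-3\,\bigl\langle\xi P/(wF^4)\bigr\rangle\quad\text{for all quadrics }P.
\end{equation}
If $\xi=wP'$, there is no pole along $w=0$, so the $G_i$ contribute nothing. The right side is then a fixed nonzero multiple of $b_\gamma(P,P')$.

\begin{proposition}\label{prop:sweep}
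The space $\cZ$ is smooth, and $(F,z)\mapsto f$ is a submersion. On the tangent space of each of its fibres, $\dot z$ ranges over the hyperplane $q^\perp\subset T_f$. Moreover $\theta(z,\tau)=0$ on $\cZ$, and $d\theta=c\,q$ for a holomorphic function $c$ on $\cZ$.
\end{proposition}

Here and below, $d\theta\in T_f^*=R_2$ is the differential with respect to $z$.

\begin{proof}
For $P=\partial F/\partial x_i$ the form $P\,\Omega/(wF^3)$ is exact. So~\eqref{eq:Z} consists of $29$ equations, indexed by the quadrics modulo these seven derivatives. The form $b_\gamma$ has a one-dimensional kernel on this quotient, spanned by $\partial_wF$. As $\xi$ ranges over the cubics divisible by $w$, the right side of~\eqref{eq:tangent} therefore ranges over all functionals on the quotient that kill $\partial_wF$. The left side takes the value $\dot z(q)$ on $\partial_wF$, and $q\neq0$ in $R_2$. So the $29$ equations have independent differentials even when $f$ is fixed, and in that case~\eqref{eq:tangent} can be solved for $\xi$ exactly when $\dot z(q)=0$.

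By Theorem~\ref{thm:param}(i), $\theta$ vanishes on $\cZ$. Hence $d\theta$ vanishes on $q^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}(ii)]
The image of $\cZ$ in $S_3$ is open. For $f$ in this image, the fibre of $\cZ$ maps to $\Theta$ with constant rank $20$. So its image contains a nonempty open subset of the smooth locus of $\Theta$.
\end{proof}

\section{Bilinear equations}\label{sec:hirota}

Subsection~\ref{sub:identity} derives an identity along $\Theta$ from the parametrization. Subsection~\ref{sub:extend} turns it into an equation on $JX$ and extends that equation to every smooth cubic. We write $\theta_B=\partial_B\theta$.

For $D$ of even order, $[D]$ is a section of $\OO(2\Theta)$. Let $Q\in\Sym^2T$ and $B\in T$. Expanding~\eqref{eq:hirota} at a point where $\theta=0$ gives
\begin{equation}\label{eq:expand}
 [Q]=-2\,Q(d\theta,d\theta),\qquad
 [BC_\ell]=-2\,\theta_B\,C_\ell\theta-6\bigl(Q_{\ell\,d\theta}\,\theta_B-Q_{\ell\,d\theta_B}\,\theta\bigr),
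\end{equation}
where the subscripts $\ell\,d\theta,\ \ell\,d\theta_B\in R_3$ are evaluated at that point.

\subsection{An identity along the theta divisor}\label{sub:identity}
Fix $f$ in the image of $\cZ$, and fix a linear section $R_2\to S_2$, through which we regard elements of $R_2$ as polynomials. For $\xi\in S_3$ and $P\in S_2$, define $\Gamma_\xi P\in R_2$ by
\[
 \pi_f(\Gamma_\xi P)=\partial_\xi\pi_f(P).
\]

\begin{proposition}\label{prop:identity}
At every point of a nonempty open subset of the smooth locus of $\{\theta=0\}$, there is $\mu\in V$ such that
\begin{equation}\label{eq:identity}
 Q_{\ell\,d\theta}\,\theta_B-Q_{\ell\,d\theta_B}\,\theta=B\bigl(\Gamma_{\ell\,d\theta}\,d\theta\bigr)+B(\ell\mu)
\end{equation}
for all $\ell\in V$ and all $B\in T$ with $\theta_B=0$ at that point.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:sweep}, it suffices to treat a point $(F,z)\in\cZ$ over $f$ with $c\neq0$. A substitution $x\mapsto x+wv$ preserves $f$, $w$, $\Omega$ and $z$, and adds $\partial_vf$ to $q$. After transporting $\cZ$ by such a substitution, we may assume that $q$ is the chosen lift of its class.

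\smallskip\noindent\emph{Step 1: the heat equation.} For a cubic $\xi$ in eight variables, put
\[
 \Lambda(\xi)=-3\,\bigl\langle\xi\,\partial_wF/(wF^4)\bigr\rangle.
\]
Since $\partial_wF$ lies in the kernel of $b_\gamma$, this depends only on $\xi|_{w=0}$. For a tangent vector $(\xi,\dot z)$ to $\cZ$, equation~\eqref{eq:tangent} with $P=\partial_wF$ gives $\dot z(q)=\Lambda(\xi)$. Every element of $S_3$ is the restriction of such a $\xi$. Differentiating $\theta=0$ along $\cZ$ and using~\eqref{eq:heat}, we obtain
\begin{equation}\label{eq:Lambda}
 Q_\xi\theta+c\,\Lambda(\xi)=0\qquad\text{for all }\xi\in S_3.
\end{equation}

\smallskip\noindent\emph{Step 2: moving the hyperplane.} Put $F_t(x,w)=F(x,w+t\ell)$. These sixfolds are all projectively isomorphic, so the path lifts to $\cZ$, with $\xi=\ell\,\partial_wF$. By~\eqref{eq:F},
\[
 \dot f=\ell q,\qquad\dot q=2\ell m.
\]
For $P\in S_2$, equations~\eqref{eq:tangent} and~\eqref{eq:Lambda} give
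\begin{equation}\label{eq:velocity}
 \dot z(P)=-3\,\bigl\langle\ell P\,\partial_wF/(wF^4)\bigr\rangle=\Lambda(\ell P)=-c^{-1}Q_{\ell P}\,\theta.
\end{equation}

\smallskip\noindent\emph{Step 3: the gradient.} In the coordinates~\eqref{eq:coordinates}, the equality $d\theta=c\,q$ says that $(\partial\theta/\partial z_i)_i=c\,\pi_f(q)$. Differentiate this along the path and pair the result with $B$. The derivative of $c$ drops out, since $B(q)=0$, and we get
\[
 Q_{\ell q}\,\theta_B+\dot z(d\theta_B)=c\,B\bigl(\Gamma_{\ell q}\,q+2\ell m\bigr).
\]
Substitute~\eqref{eq:velocity} with $P=d\theta_B$ and multiply by $c$. This is~\eqref{eq:identity}, with $\mu=2c^2m$.
\end{proof}

\subsection{Extension to all smooth cubics}\label{sub:extend}

\begin{proof}[Proof of Theorem~\ref{thm:hirota}]
\emph{Step 1: cubics in the image of $\cZ$.} For $\ell\in V$ and $B\in T$, let $Q_{\ell,B}\in\Sym^2T$ be the quadratic form $P\mapsto-3B(\Gamma_{\ell P}P)$ on $R_2$, and put
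\[
 H(\ell,B)=[BC_\ell+Q_{\ell,B}].
\]
This is bilinear in $(\ell,B)$, so $H$ is a section of $\Hom(V,R_2)\otimes\OO(2\Theta)$. By~\eqref{eq:expand} and Proposition~\ref{prop:identity}, at each point of a nonempty open subset of the smooth locus $\Theta^{\mathrm{sm}}$ there are $\mu\in V$ and $\eta\in V^*$ with
\begin{equation}\label{eq:H}
 H(\ell,B)=B(\ell\mu)+\eta(\ell)\,\theta_B\qquad\text{for all }\ell\in V,\ B\in T.
\end{equation}
At a smooth point, the right side determines $(\mu,\eta)$. Indeed, its second term has rank at most one, while the first has rank at least six if $\mu\neq0$, by Lemma~\ref{lem:factors}(i). So~\eqref{eq:H} says that $H$ lies in a holomorphic subbundle of rank $14$. By Corollary~\ref{cor:normal}, $\Theta^{\mathrm{sm}}$ is connected, so~\eqref{eq:H} holds on all of it, and $\eta(\ell)$ is a holomorphic section of $\OO(\Theta)$ there.

By normality, $\eta(\ell)$ extends to $\Theta$. The sections of $\OO(\Theta)|_\Theta$ are the first derivatives of $\theta$, so $\eta(\ell)=\theta_{L_\ell}$ for some $L_\ell\in T$. On $\Theta$ we have $[BL_\ell]=-2\theta_B\theta_{L_\ell}$. Hence, if $\sum_iB_i\ell_i=0$, the section
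\[
 \Bigl[\sum_i\bigl(B_iC_{\ell_i}+Q_{\ell_i,B_i}+\tfrac12B_iL_{\ell_i}\bigr)\Bigr]
\]
vanishes on $\Theta$. Its quotient by $\theta$ is a section of $\OO(\Theta)$, so it is a constant multiple of $\theta^2=[1]$. This proves the theorem for $f$ in a nonempty analytic open set.

\smallskip\noindent\emph{Step 2: all cubics.} For every smooth cubic, $\Theta$ is irreducible and ample, so its Gauss map is dominant. By~\eqref{eq:expand}, the map $(Q,e)\mapsto[Q+e]$ is then injective. Its image is therefore a holomorphic subbundle $\mathcal E$ of the bundle with fibres $H^0(JX,2\Theta)$ over the space of smooth cubics.

Multiplying $\theta$ by the exponential of a quadratic form changes $[D]$, as a section of $\OO(2\Theta)$, by expressions of lower order. So $\mathcal E$ is independent of the symplectic basis, and so is the condition $[D]\in\mathcal E$ for $D\in\Sym^4T$.

The contraction $V\otimes T_f\to V^*$ is surjective by Lemma~\ref{lem:factors}(i), so its kernels form a vector bundle. Thus the condition that $[\sum B_iC_{\ell_i}]\in\mathcal E$ for all elements of this kernel defines a closed analytic subset of the connected manifold of smooth cubics. It has nonempty interior by Step~1, so it is everything.
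\end{proof}

\section{Global Torelli}\label{sec:torelli}

Let $X$ and $X'$ be as in Theorem~\ref{thm:torelli}, and mark the objects attached to $X'$ with a prime. The given isomorphism identifies $T$ with $T'\subset(S_2')^*$. Subsection~\ref{sub:operators} shows that it matches the operators~\eqref{eq:C}, and Subsection~\ref{sub:reconstruct} recovers the cubic from them.

\subsection{Recovering the cubic operators}\label{sub:operators}
In this subsection, ranks of matrices, kernels and determinants refer to $T'\subset(S_2')^*$. We write $\langle D,\Phi\rangle=D(\partial)\Phi$ for an operator and a polynomial of the same degree. For $A\in T$, let $\Phi_A(y)$ be the part of degree four in $y$ of $\det(A+y)\det(A-y)$.

\begin{lemma}\label{lem:rank}
For every $A\in T$, the bilinear form $(\ell,B)\mapsto\langle C_\ell,\partial_B\Phi_A\rangle$ on $V\times T$ is zero or has rank at least six.
\end{lemma}

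\begin{proof}
The isomorphism carries $\Theta'$ to a translate of $\Theta$. By Proposition~\ref{prop:cone} for $X'$, there is a point $z_0$ at which the Taylor expansion of $\theta$ begins with a nonzero multiple of $\det|_{T'}$. Expand the equations of Theorem~\ref{thm:hirota} for $X$ at $z_0$. The terms $[Q]$ and $[e]$ vanish there to order at least $12$. So the terms of order $10$ give
\[
 \sum_i\langle C_{\ell_i},\partial_{B_i}\Phi_A\rangle=0\qquad\text{whenever }\sum_iB_i\ell_i=0.
\]
Hence the bilinear form factors through the contraction $V\otimes T\to V^*$. It is therefore $(\ell,B)\mapsto B(\ell\mu)$ for some $\mu\in V$, and Lemma~\ref{lem:factors}(i) applies.
\end{proof}

\begin{proposition}\label{prop:operators}
There is a linear isomorphism $\varphi:V\to V'$ with $C_\ell=C'_{\varphi(\ell)}$ for all $\ell\in V$.
\end{proposition}

\begin{proof}
Regard $C_\ell$ as a linear form on the cubic polynomials in a symmetric matrix $y\in(S_2')^*$. Under $\GL(V')$ these decompose into Schur modules,
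\[
 \Sym^3(\Sym^2V')=\mathbf S_6V'\oplus\mathbf S_{4,2}V'\oplus\mathbf S_{2,2,2}V',
\]
where the last summand is spanned by the $3\times3$ minors. We show that $C_\ell$ vanishes on the last two summands.

\smallskip\noindent\emph{Step 1: matrices of rank five.} Let $u,v\in V'$ be general, and choose $A\in T$ with kernel $\langle u,v\rangle$, by Lemma~\ref{lem:matrices}(ii). The expansion of $\det(A+y)$ begins with a nonzero multiple of
\[
 M(y)=y(u^2)\,y(v^2)-y(uv)^2,
\]
so $\Phi_A$ is a nonzero multiple of $M^2$. The derivative $\partial_BM$ depends only on $B(u^2)$, $B(uv)$ and $B(v^2)$. The form of Lemma~\ref{lem:rank} thus has rank at most three, and so it vanishes. These three values can be prescribed freely, again by Lemma~\ref{lem:matrices}(ii). Hence $C_\ell$ kills $y(u^2)M(y)$. This polynomial is a highest weight vector of $\mathbf S_{4,2}V'$, so as $u$ and $v$ vary such polynomials span that summand.

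We can therefore write $C_\ell=C_\ell^{(6)}+C_\ell^{(2,2,2)}$, where each term vanishes on the other two summands.

\smallskip\noindent\emph{Step 2: matrices of rank six.} Let $A$ be a smooth point of $\{\det=0\}\subset T$. Choose a basis $u_0,\dots,u_6$ of $V'$ in which $A=\operatorname{diag}(0,1,\dots,1)$, and write $y_{ik}=y(u_iu_k)$. Then $\det(A+y)=\sum_{r\geq1}d_r(y)$, where $d_r$ is the sum of the principal $r\times r$ minors containing the index $0$. So
\[
 \Phi_A=d_2^2-2d_1d_3.
\]

The form $C^{(6)}_\ell$ is a combination of evaluations at matrices of rank one. For such a matrix $y$, the product $\det(A+sy+\epsilon B)\det(A-sy-\epsilon B)$ has degree at most two in $s$. Its coefficient of $s^3\epsilon$, which is $\partial_B\Phi_A(y)$, is therefore zero. Thus $C_\ell^{(6)}$ kills $\partial_B\Phi_A$.

By Pieri's rule, $C_\ell^{(2,2,2)}$ kills the cubics in the ideal generated by $\mathbf S_4V'$, that is, by the quadrics $y_{ij}y_{kl}+y_{ik}y_{jl}+y_{il}y_{jk}$. Modulo this ideal,
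\[
 y_{ii}y_{ik}\equiv0,\qquad y_{ik}y_{il}\equiv-\tfrac12y_{ii}y_{kl}.
\]
So a monomial in which some index occurs at least three times is zero. The index $0$ occurs four times in each monomial of $\Phi_A$, so only the derivative with respect to $y_{00}$ survives. The same relations show that a principal minor of size two or three is congruent to $\frac32$ or $3$ times the product of its diagonal entries, respectively. With $W=y_{00}\sum_{0<i<k}y_{ii}y_{kk}$, we find $d_3\equiv3W$ and
\[
 \frac{\partial\Phi_A}{\partial y_{00}}=2d_2\frac{\partial d_2}{\partial y_{00}}-2d_3-2d_1\frac{\partial d_3}{\partial y_{00}}\equiv6W-6W-3W\equiv-d_3.
\]
Consequently
\[
 \langle C_\ell,\partial_B\Phi_A\rangle=-B(u_0^2)\,\bigl\langle C_\ell^{(2,2,2)},d_3\bigr\rangle.
\]
This form has rank at most one, so it vanishes by Lemma~\ref{lem:rank}. Since $u_0^2\notin\Jac_2'$ by Lemma~\ref{lem:matrices}(iii), we get $\langle C_\ell^{(2,2,2)},d_3\rangle=0$.

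\smallskip\noindent\emph{Step 3: conclusion.} Step~2 says that the quartic $C_\ell^{(2,2,2)}(\partial)\det$ vanishes at every smooth point of $\{\det=0\}\subset T$. This hypersurface is irreducible of degree seven, so the quartic vanishes on $T$. It is a combination of $4\times4$ minors, so it is zero by Lemma~\ref{lem:matrices}(i). By Laplace expansion, $D\mapsto D(\partial)\det$ is nonzero on the irreducible $\SL(V')$-module $(\mathbf S_{2,2,2}V')^*$, and hence injective on it. So $C_\ell^{(2,2,2)}=0$.

It follows that $C_\ell$ factors through the multiplication map $\Sym^3S_2'\to S_6'$. Since $C_\ell\in\Sym^3T'$, it kills $\Jac'_2S_4'$, and so it is a linear form on $R_6'$. By Gorenstein duality, $C_\ell=C'_{\varphi(\ell)}$ for a unique $\varphi(\ell)\in V'$. The map $\varphi$ is linear, and it is injective by Gorenstein duality for $R$.
\end{proof}

\subsection{Reconstruction of the cubic}\label{sub:reconstruct}
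The last step is a case of Donagi's symmetrizer construction \cite{Don83}.

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
Identify $V$ with $V'$ by $\varphi$, and let $\psi:R_2\to R_2'$ be dual to the identification of tangent spaces. Proposition~\ref{prop:operators} says that
\[
 \res(\ell P_1P_2P_3)=\res'\bigl(\ell\,\psi(P_1)\psi(P_2)\psi(P_3)\bigr).
\]
Products of two quadrics span $R_4'$, which is dual to $R_3'$. So a relation $\sum\ell_iP_i=0$ in $R_3$ implies $\sum\ell_i\psi(P_i)=0$ in $R_3'$.

We claim that, for $r=1,2$, elements $c_1,\dots,c_7\in R_r'$ with $x_ic_k=x_kc_i$ for all $i,k$ have the form $c_i=x_ic$, for a unique $c\in R_{r-1}'$. The obstruction is a Koszul homology class in $\Tor^S_6(R',\C)$, of degree $r+6$. Since $R'$ is a complete intersection of quadrics, this group is concentrated in degree $12$. Uniqueness holds because the socle lies in degree seven.

For $u\in V$, apply the claim to $c_i=\psi(ux_i)$. We get a linear map $\chi:V\to V$ with $\psi(uv)=\chi(u)\,v$ in $R_2'$ for all $u,v\in V$. The left side is symmetric in $u$ and $v$, so the claim applies to $c_i=\chi(x_i)$ and shows that $\chi$ is a scalar. It is nonzero because $\psi$ is an isomorphism. Thus $\psi$ is induced by a multiple of the identity of $S_2$, and $\Jac_2=\Jac_2'$. Smooth hypersurfaces with the same Jacobian ideal are projectively isomorphic \cite[Proposition~1.1]{Don83}.
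\end{proof}

\end{document}
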